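\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\bb}{\mathfrak b}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Go}{G^\circ}
\newcommand{\A}{\mathsf A}
\newcommand{\V}{\mathcal V}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\cat}{\mathscr C}
\newcommand{\St}{\mathrm{St}}
\newcommand{\qd}{\mathsf d}
\newcommand{\mt}{\mathsf t}
\newcommand{\mm}{\mathsf m}
\newcommand{\wh}{\widehat}
\newcommand{\brk}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
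\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Exact holonomy braidings]{Exact holonomy braidings and quantum invariants of links with flat $G$-connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blanchet, Geer, Patureau-Mirand and Reshetikhin obtained from unrestricted quantum $\mathfrak{sl}(2)$ an invariant of links with a flat $\SL_2(\C)$ connection. It is defined up to a root of unity and excludes parabolic meridians. For every simply connected complex simple Lie group $G$, we show that the holonomy braiding of cyclic modules at a root of unity of odd order $\ell$ (prime to $3$ in type $G_2$) can be normalized holomorphically so that the braid relation holds exactly. This gives a complex valued invariant, with no phase ambiguity, of links with a decorated flat $G$-connection. If $\ell$ avoids finitely many primes determined by $G$, every flat connection can be decorated.
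\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At a root of unity, the De Concini--Kac quantum group of a complex simple Lie group $G$ has a large center. Its simple modules form families parametrized, up to finite covers, by a dense open subset of $G$. These modules are not braided. However, conjugation by the $R$-matrix survives as a birational automorphism \cite{Re,Ga}. Kashaev and Reshetikhin \cite{KR1,KR2} saw that it changes central characters as a crossing changes the holonomies of a flat connection, and they used this \emph{holonomy braiding} to study open tangles.

Blanchet, Geer, Patureau-Mirand and Reshetikhin \cite{BGPR} combined the holonomy braiding with modified traces to define an invariant of links with a flat connection. Their main theorem has three limitations: the group is $\SL_2(\C)$, parabolic meridians are excluded, and the value is only known up to a root of unity. The last one arises because an isomorphism of matrix algebras determines an operator only up to a scalar.

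There has since been much progress for $\SL_2(\C)$. Chen, McPhail-Snyder, Morrison and Snyder \cite{CMMS} avoid the scalar by using bimodules, which gives a different invariant. McPhail-Snyder and Reshetikhin \cite{MR} computed the braiding at $q=e^{i\pi/N}$ in terms of quantum dilogarithms. From these formulas McPhail-Snyder \cite{Mc} obtained an invariant with no phase ambiguity, which allows parabolic meridians and depends on logarithms of their eigenvalues. In higher rank, the link invariants of the unrolled quantum group \cite{GP1,GP2} cover diagonal connections, and a different approach to $\mathsf{PGL}_n$ local systems on fibered link complements is studied in \cite{QT}. We know of no higher rank version of the link invariant of \cite{BGPR}, even modulo roots of unity.

In this paper we remove all three limitations. Let $G$ be any simply connected complex simple Lie group, and let $\ell\ge3$ be odd and prime to $3$ in type $G_2$. Our first main result, Theorem \ref{T:lin}, does not involve quantum groups. It says that a holonomy braiding of matrix algebras lifts to an exact holomorphic braiding of vector spaces, provided it lifts at the trivial connection. Our second, Theorem \ref{T:main}, gives a gauge invariant $Z(L)\in\C$ of framed oriented links in $S^3$ with a flat $G$-connection on the complement and an admissible \emph{decoration}. A decoration consists of an invariant Borel subgroup and a logarithm of the meridian eigenvalues for each component. The invariant is holomorphic and extends that of the unrolled quantum group. For $\SL_2(\C)$ it refines the invariant of \cite{BGPR}, up to a nowhere vanishing normalization factor. If $\ell$ is prime to the determinant of the Cartan matrix and to the coefficients of the highest root, then every flat connection has an admissible decoration (Lemma \ref{L:exist}), even when its meridians are singular or not semisimple.

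No formula for the braiding is needed. The first obstruction to lifting it is a class in $H^2(\,\cdot\,;\C^*)$. We compute its residues along the complement of the big Bruhat cell and find that it is governed by $H^3(G)$ and $H^2(G/B)$. Both groups are represented by holomorphic forms, and we cancel the obstruction by prescribing the curvature of a determinant line.

Several ingredients are borrowed. Decorations, and the idea that a Chern--Simons term should correct the phase, come from \cite{Mc,MR}. Labels on regions go back to the rack spaces of \cite{FRS} and are used in another form in \cite{Mc}. Our $2$-form is that of \cite{AMM}, and the residue argument is modeled on the use of Bruhat cells in \cite{BD}. The matrices describing the braiding are Alekseev's \cite{Al}, see also \cite{BR}. The use of the Steinberg module to compute a scalar follows \cite{GP2,BGPR}.

We do not treat even $\ell$, where the case of $\SL_2(\C)$ is covered by \cite{BGPR,Mc}. We also do not obtain the extension to closed $3$-manifolds proposed in \cite{BGPR}. A surgery formula would add up link invariants, so removing their phase ambiguity is a prerequisite for it.

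Section \ref{S:colors} introduces the colors of diagrams, and Section \ref{S:lin} proves the lifting theorem. Section \ref{S:qg} applies it to the quantum group, and Section \ref{S:inv} constructs the invariants. Two longer proofs are given in the appendices.

\section{Decorated connections and shadows}\label{S:colors}
This section defines the quandle which colors our links and records the topology of the spaces of colored edges and crossings.

\subsection{Basic definitions}
Fix opposite Borel subgroups $B=B_+$ and $B_-$ of $G$ and let $T=B\cap B_-$. The Lie algebras of $G,B,T$ are $\g,\bb,\h$. Write $W$ for the Weyl group, $\Phi^+$ for the positive roots, $\varrho$ for their half sum, $\alpha_i$ for the simple roots, $\omega_i$ for the fundamental weights and $P$ for the weight lattice. We identify $\h$ with $\h^*$ using the invariant form on $\g$ for which short roots have square length $2$. Fix $\ell$ as in the introduction and set
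$$n=\ell^{|\Phi^+|}.$$

Consider the triples $(h,b,\lambda)\in G\times B\times\h$ with $b\in e^\lambda[B,B]$. The group $B$ acts freely on them by $(h,b,\lambda)b'=(hb',b'^{-1}bb',\lambda)$. To an orbit $x=[h,b,\lambda]$ we attach the Borel subgroup $hBh^{-1}$ and the elements
$$\mu(x)=hbh^{-1}\in G,\qquad \tau(x)=e^{\lambda/\ell}\in T.$$
We call $x$, $\lambda$ or $\tau$ \emph{unramified} if every root which is trivial on $\tau^\ell$ is trivial on $\tau$. As $G$ is simply connected, this means that $\tau$ and $\tau^\ell$ have the same stabilizer in $W$ \cite{SS}. Equivalently, the $\ell$-th power map of $T/W$ is \'etale at $\tau$. The unramified $\lambda$ form the complement $\h'\subset\h$ of a locally finite union of hyperplanes.

\begin{definition}
A \emph{color} is an orbit $x$ which is unramified or for which $\mu(x)$ is regular. Let $X$ be the set of colors and $\wh X\to X$ the principal $B$-bundle of triples.
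\end{definition}

The group $G$ acts on $\wh X$ and $X$ by left multiplication on $h$, and $x\rhd y=\mu(x)\cdot y$ makes $X$ a quandle. For $\lambda\in\h'$ we call $x_\lambda=[1,e^\lambda,\lambda]$ a \emph{diagonal} color. The $G$-orbits of diagonal colors are dense in $X$. The set $\mu(X)$ contains $\mu(x_0)=1$ and the dense open set of regular elements.

\begin{lemma}\label{L:X}
The complex manifold $X$ is connected and simply connected, and $H_2(X;\Z)=H_2(G/B;\Z)$.
\end{lemma}
\begin{proof}
The manifold of all orbits fibers over $G/B$ with contractible fibers. Regular elements are dense in each coset $e^\lambda[B,B]$ \cite{St}. So the complement of $X$ is a closed analytic subset of codimension at least $2$.
\end{proof}

\subsection{Decorated links}
Let $L\subset S^3$ be a framed oriented link and let $\rho:\pi_1(S^3\setminus L)\to G$ be the holonomy of a flat connection. Choose a meridian and longitude $(m_j,l_j)$ for each component. A \emph{decoration} of $\rho$ gives each component a color which is fixed by $\rho(l_j)$ and is sent by $\mu$ to $\rho(m_j)$. It is \emph{admissible} if at least one of these colors is unramified.

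Equivalently, a decorated link is an $X$-link in the sense of \cite[\S2]{BGPR}. It is described by an $X$-coloring of a diagram. An upward positive crossing with bottom colors $(x,y)$ has top colors $(x\rhd y,x)$, and a negative crossing obeys the inverse rule. We orient meridians so that this is the Wirtinger relation. Decorated tangles are defined by such colorings too. Gauge transformations act on all colors by one element of $G$.

\begin{lemma}\label{L:exist}
Suppose that $\ell$ is prime to the determinant of the Cartan matrix and to the coefficients of the highest root. Then every $\rho$ has a decoration with all colors unramified.
\end{lemma}
\begin{proof}
A commuting pair in $G$ is a limit of pairs lying in maximal tori \cite{Ri}. As $G/B$ is compact, $\rho(m_j)$ and $\rho(l_j)$ lie in some $hBh^{-1}$. Write $\rho(m_j)=hbh^{-1}$ with $b\in s[B,B]$ and $s\in T$. Let $\Phi_s$ be the set of roots trivial on $s$, and $T_s\subset T$ the intersection of their kernels. The component group of $T_s$ is dual to the torsion of $P/\Z\Phi_s$. Its order involves only bad primes and divisors of the Cartan determinant \cite[I.4]{SS}, so it is prime to $\ell$. Hence $s=\tau^\ell$ with $\tau\in T_s$. Choose $\lambda$ with $e^{\lambda/\ell}=\tau$ and use the color $[h,b,\lambda]$.
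\end{proof}

\subsection{Shadows}\label{SS:shadows}
The big cell $\Go=B_-B$ is the set where the principal minors $\mm_i$ are nonzero. The divisor of $\mm_i$ is the closure $D_i$ of the cell $C_i=B_-s_iB$, where $s_i$ is a simple reflection.

A \emph{shadow} of a colored diagram labels its regions by elements of $G$. If $u$ is on the left of an oriented edge of color $x$, then $u\mu(x)$ must be on its right. The label $u$ of the leftmost region is arbitrary and determines the others. The shadow is \emph{good} if all labels lie in $\Go$. This holds for $u$ in a dense open subset of $G$.

Let $E=\{(u,x):u,\,u\mu(x)\in\Go\}$ be the space of good edges. Let $S\subset G\times X^2$ be the space of good positive crossings. The crossing $(u,x,y)$ has a left, a bottom, a top and a right region. Its edges are
$$e_1=(u,x),\quad e_2=(u\mu(x),y),\quad e_4=(u,x\rhd y),\quad e_3=(u\mu(x\rhd y),x),$$
with $e_1,e_2$ at the bottom and $e_4,e_3$ at the top. Each $e_k:S\to E$ is a submersion. For forms and cohomology classes on $E$ we put
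$$\delta=e_1^*+e_2^*-e_3^*-e_4^*.$$
Using $\wh X$ in place of $X$ gives $\wh E$, $\wh S$ and a map $\delta$ between their forms.

Let $K\subset G\times X^3$ be the set of $(u,x,y,z)$ for which both sides of the positive Reidemeister III move are good. Put $g_1=\mu(x)$, $g_2=\mu(x\rhd y)$ and $g_3=\mu(x\rhd(y\rhd z))$. The labels which occur are $u_I=u\prod_{k\in I}g_k$ for $I\subset\{1,2,3\}$, with the product in decreasing order. List a crossing by its left, bottom, top and right regions. Then the two sides of the move consist of
\begin{equation}\label{E:six}
\begin{gathered}
{}[\emptyset;1;2;12],\quad[2;12;23;123],\quad[\emptyset;2;3;23],\\
\text{and}\quad[1;12;13;123],\quad[\emptyset;1;3;13],\quad[3;13;23;123].
\end{gathered}
\end{equation}

\begin{lemma}\label{L:div}
The complements of $E$, $S$ and $K$ in the simply connected manifolds $G\times X^k$, $k=1,2,3$, are the unions of the hypersurfaces $\{u_I\in D_i\}$, $I\subset\{1,\dots,k\}$. These are irreducible and pairwise distinct.
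\end{lemma}
\begin{proof}
Taking $u_I$ as a coordinate identifies the hypersurface with $D_i\times X^k$. Suppose $j\in I\setminus I'$, and set all $g_m=1$ except $g_j$. Then $(u_I,u_{I'})=(ug_j,u)$ ranges over a set containing all pairs whose ratio is regular. So $u_I\in D_i$ and $u_{I'}\in D_{i'}$ are different conditions.
\end{proof}

\section{Projective braidings versus exact braidings}\label{S:lin}
Here we show that the scalars in a holonomy braiding can be chosen coherently. All bundles, maps and forms in this section are holomorphic.

\subsection{Linearizations}
\begin{definition}
A \emph{projective braiding} is a bundle $\A$ of $n\times n$ matrix algebras on $E$, with an algebra isomorphism $\sigma:\A_{e_1}\otimes\A_{e_2}\to\A_{e_4}\otimes\A_{e_3}$ over $S$ which satisfies the braid relation over $K$. A \emph{linearization} is a vector bundle $\V$ on $E$ with $\A\cong\End\V$, and an isomorphism
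$$c:\V_{e_1}\otimes\V_{e_2}\to\V_{e_4}\otimes\V_{e_3}$$
over $S$, such that $c$ \emph{implements} $\sigma$, meaning $\sigma(z)=czc^{-1}$, and
\begin{equation}\label{E:braid}
(c\otimes\Id)(\Id\otimes c)(c\otimes\Id)=(\Id\otimes c)(c\otimes\Id)(\Id\otimes c)\quad\text{over }K.
\end{equation}
\end{definition}

\begin{theorem}\label{T:lin}
Let $(\A,\sigma)$ be a projective braiding. Suppose that at the crossing $(1,x_0,x_0)$ the map $\sigma$ is implemented by a solution of the ordinary braid relation. Then $(\A,\sigma)$ has a linearization.
\end{theorem}
The proof occupies the rest of this section.

\subsection{A closed $2$-form on edges}
For a $G$-valued function $g$ put $\theta_g=g^{-1}dg$ and $\bar\theta_g=dg\,g^{-1}$. Pairings of $\g$-valued forms include the wedge product. The bi-invariant form $\eta=\frac1{12}(\theta,[\theta,\theta])$ spans $H^3(G;\C)$, vanishes on $B$, and satisfies
\begin{equation}\label{E:PW}
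\eta(gg')=\eta(g)+\eta(g')-\tfrac12d(\theta_g,\bar\theta_{g'}).
\end{equation}
The affine variety $\Go$ retracts onto $T$, so we can fix a $2$-form $\varpi$ on $\Go$ with $d\varpi=\eta$. Define forms on $\wh X$ and $\wh E$ by
\begin{align*}
\omega&=\tfrac12(\Ad_b\theta_h,\theta_h)+\tfrac12(\theta_h,\theta_b+\bar\theta_b),\\
\Omega&=\omega+\tfrac12(\theta_u,\bar\theta_\mu)+\varpi(u\mu)-\varpi(u).
\end{align*}
The form $\omega$ is pulled back from the double of \cite{AMM}. Write $\iota_\zeta$ for contraction with the vector field of $\zeta\in\bb$ under the right action of $B$.

\begin{lemma}\label{L:form}
The form $\Omega$ is closed and $B$-invariant. It satisfies $\iota_\zeta\Omega=(\zeta,d\lambda)$ and $\delta\Omega=0$.
\end{lemma}
\begin{proof}
Invariance is clear. Applying \eqref{E:PW} twice to $hbh^{-1}$ gives $d\omega=-\eta(\mu)$. Applying it to $u\mu$ then gives $d\Omega=0$. We have $\iota_\zeta\theta_h=\zeta$ and $\iota_\zeta(\theta_b+\bar\theta_b)=\Ad_b\zeta-\Ad_b^{-1}\zeta$. Hence $\iota_\zeta\Omega=\frac12(\zeta,\theta_b+\bar\theta_b)=(\zeta,d\lambda)$.

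For $x,y\in\wh X$ put $g=\mu(x)$ and $g'=\mu(y)$. Then
$$e_1^*\Omega+e_2^*\Omega=\big[\omega(x)+\omega(y)+\tfrac12(\theta_g,\bar\theta_{g'})\big]+\tfrac12(\theta_u,\bar\theta_{gg'})+\varpi(ugg')-\varpi(u).$$
So we need the bracket to be unchanged by $(x,y)\mapsto(x\rhd y,x)$. This is the commutativity of fusion in \cite{AMM}. It follows by adding the identities
\begin{align*}
\omega(g\cdot y)&=\omega(y)+\tfrac12(\theta_g,\theta_{g'}+\bar\theta_{g'})+\tfrac12(\Ad_{g'}\theta_g,\theta_g),\\
\tfrac12(\theta_{gg'g^{-1}},\bar\theta_g)&=-\tfrac12(\theta_g,\theta_{g'})-\tfrac12(\Ad_{g'}\theta_g,\theta_g).\qedhere
\end{align*}
\end{proof}

A \emph{parameter} is a triple $p=(a,w,\beta)$, where $a\in\C$, $w\in\h$ and $\beta$ is a closed $2$-form on $\Go$. For $O\subset E$ open, let $\PP_p(O)$ be the set of $B$-invariant $1$-forms $\alpha$ on the preimage of $O$ in $\wh E$ such that
\begin{equation}\label{E:P}
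d\alpha=a\Omega+\beta(u\mu)-\beta(u),\qquad \iota_\zeta\alpha=-(\zeta,a\lambda+w).
\end{equation}
Such forms exist locally. Indeed, in a local trivialization of $\wh E$ with fiber coordinate $b'$, the form $\alpha'=-(\theta_{b'},a\lambda+w)$ is invariant and satisfies the second equation. By Lemma \ref{L:form}, the error in the first equation is a closed $2$-form pulled back from $E$, so it has a local primitive on $E$.

Thus $\PP_p$ is a torsor under the sheaf of closed $1$-forms on $E$. Choose local sections $\alpha_j$ on a fine cover and write $\alpha_j-\alpha_k=df_{jk}$. The \v Cech coboundary of $(f_{jk})$ defines a class $[\PP_p]\in H^2(E;\C)$, which is linear in $p$. For any local sections $\alpha_1,\dots,\alpha_4$, the form
\begin{equation}\label{E:dalpha}
e_1^*\alpha_1+e_2^*\alpha_2-e_3^*\alpha_3-e_4^*\alpha_4
\end{equation}
is closed because $\delta\Omega=0$. It is $B\times B$-invariant and its vertical parts cancel, so it descends from $\wh S$ to $S$. In particular $\delta[\PP_p]=0$. The following converse is the main step.

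\begin{proposition}\label{P:res}
Every class $o\in H^2(E;\C^*)$ with $\delta o=0$ equals $\exp[\PP_p]$ for some parameter $p$.
\end{proposition}
This is proved in Appendix \ref{A:res}. We write cohomology groups additively.

\subsection{Horizontal braidings}
A \emph{$p$-splitting} over $O\subset E$ is a vector bundle $\V$ with $\A\cong\End\V$, together with a map of sheaves $v\mapsto\alpha(v)$ from nowhere zero sections of $\det\V$ to $\PP_p$, such that
$$\alpha(fv)=\alpha(v)+n^{-1}d\log f.$$
Locally, $p$-splittings exist and any two are isomorphic. Their automorphisms are the locally constant scalars. So there is a class $o_p\in H^2(E;\C^*)$ which vanishes exactly when a global $p$-splitting exists.

To compute it, take local bundles $\V_j$ with volume elements $v_j$ and volume preserving $\A$-linear transition maps. On triple overlaps these give a cocycle representing $o_0$. Now set $\alpha(v_j)=\alpha_j$. The transition maps become isomorphisms of $p$-splittings after multiplication by $e^{\pm f_{jk}}$. Therefore
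\begin{equation}\label{E:op}
o_p=o_0\pm\exp[\PP_p].
\end{equation}

Take $p$-splittings near the four edges of a crossing, with volume elements $v_k$. By the Skolem--Noether theorem, $\sigma$ is locally implemented by a map $c$, unique up to an invertible function. Throughout, $\det c$ means the determinant of $c$ followed by the flip. It maps $(v_1\otimes v_2)^{\otimes n}$ to $f\,(v_3\otimes v_4)^{\otimes n}$ for a function $f$. We call $c$ \emph{horizontal} if
\begin{equation}\label{E:hor}
n^{-2}d\log f=e_1^*\alpha(v_1)+e_2^*\alpha(v_2)-e_3^*\alpha(v_3)-e_4^*\alpha(v_4).
\end{equation}
This condition does not depend on the $v_k$. The right side is a closed form on $S$, by \eqref{E:dalpha}. So horizontal maps exist locally and are unique up to a constant.

\begin{proof}[Proof of Theorem \ref{T:lin}]
Choose horizontal maps on a fine cover of $S$. On overlaps, after applying the transition maps of the splittings, they differ by constants. The coboundary of these constants represents $\pm\delta o_p$. Hence $\delta o_p=0$, and in particular $\delta o_0=0$. By Proposition \ref{P:res} and \eqref{E:op} there is a $p$ with $o_p=0$. Fix a global $p$-splitting $\V$.

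The horizontal maps now form a flat $\C^*$-bundle $\Lambda$ on $S$. For local horizontal maps, the two sides of \eqref{E:braid} implement the same algebra isomorphism, so their ratio is a function. By \eqref{E:hor}, their determinants have the same logarithmic derivative, since the terms of the inner edges cancel. So the ratio is locally constant. Consequently, the products of the pullbacks of $\Lambda$ over the two rows of \eqref{E:six} are isomorphic flat bundles on $K$.

Fix $i$. Let $k_l,k_b,k_t,k_r$ be the monodromies of $\Lambda$ around the hypersurfaces where the left, bottom, top or right label lies in $D_i$. By Lemma \ref{L:div}, we can compare the two rows of \eqref{E:six} around each of $u_\emptyset\in D_i$, $u_{123}\in D_i$ and $u_2\in D_i$ separately. This gives
$$k_l^2=k_l,\qquad k_r=k_r^2,\qquad k_tk_lk_b=1.$$
Thus $k_l=k_r=1$ and $k_t=k_b^{-1}$. Using the functions $\mm_i(u)$, define a flat line bundle $\mathcal N$ on $E$ which, for each $i$, has monodromy $k_b$ around $u\in D_i$ and none around $u\mu(x)\in D_i$. Then $\delta\mathcal N$ has the same monodromies as $\Lambda$. These loops generate $H_1(S)$, by Lemma \ref{L:div}. Replacing $\V$ by $\V\otimes\mathcal N$ replaces $\Lambda$ by $\Lambda\otimes(\delta\mathcal N)^{-1}$, which is trivial.

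We therefore have a global horizontal $c$. As $K$ is connected, \eqref{E:braid} holds up to a single constant. At $(1,x_0,x_0,x_0)$ all six crossings are the same point of $S$, where $c$ is a multiple of a solution of the braid relation. So the constant is $1$.
\end{proof}

\section{An exact braiding from cyclic quantum $\g$ modules}\label{S:qg}
We first build a projective braiding from the quantum group and linearize it. We then establish the two properties needed for links: the negative Reidemeister II move and the gauge invariance of the modified dimension.

\subsection{The algebra $U$ and its center}\label{SS:U}
Put $\xi^x=e^{2\pi ix/\ell}$ and $q^x=\xi^xe^{\hbar x}$. Let $U_\hbar$ be the $\C[[\hbar]]$-algebra, not completed, with generators $E_i,F_i,K_\nu$ $(\nu\in P)$ and the Drinfeld--Jimbo relations. As in \cite{GP2}, $K_\nu$ is grouplike and
$$\Delta E_i=1\otimes E_i+E_i\otimes K_{\alpha_i},\qquad\Delta F_i=K_{\alpha_i}^{-1}\otimes F_i+F_i\otimes1.$$
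The unrestricted quantum group is $U=U_\hbar/\hbar U_\hbar$. Let $Z_0$ be its central Hopf subalgebra generated by the $E_\alpha^\ell$, $F_\alpha^\ell$ and $K_{\ell\nu}$. Write $U_\chi$ for the fiber of $U$ at a character $\chi$ of $Z_0$.

Let $\cat$ be the category of finite dimensional $U$-modules on which $Z_0$ acts semisimply. It is pivotal, with pivot $\kappa=K_{2\varrho}^{1-\ell}$. The right partial trace of $f\in\End(V\otimes V')$ is $\ptr(f)=\tr_{V'}((1\otimes\kappa)f)$.

An \emph{auxiliary module} is a weight module $Y$ of type $1$ over Lusztig's divided power form \cite{Lu}, free of finite rank over $\C[[\hbar]]$. We use the same letter for its reduction modulo $\hbar$. Let one leg of the universal $R$-matrix
\begin{equation}\label{E:R}
R=q^{H\otimes H}\prod_{\alpha\in\Phi^+}\sum_{k\ge0}q_\alpha^{k(k-1)/2}\frac{(q_\alpha-q_\alpha^{-1})^k}{[k]_{q_\alpha}!}E_\alpha^k\otimes F_\alpha^k
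\end{equation}
act on $Y$, which gets the index $0$. Here $q^{H\otimes H}$ acts by $q^{(\nu,\nu')}$ on a pair of weights $\nu,\nu'$. The divided powers absorb the denominators, and we get invertible elements of $\End(Y)\otimes U_\hbar$:
$$L^+=R_{01}^{-1},\qquad L^-=R_{10},\qquad M=L^-(L^+)^{-1}.$$
They satisfy $\Delta L^\pm=L_1^\pm L_2^\pm$, and $M$ acts $U$-linearly on $Y\otimes V$ for every $V\in\cat$.

If $Y$ is a Weyl module of highest weight $\nu$, the diagonal entry of $M$ at the highest weight vector is $K_{2\nu}$. For $\nu=\omega_i$, the two entries between the weights $\omega_i$ and $\omega_i-\alpha_i$ are unit multiples of
\begin{equation}\label{E:entries}
F_iK_{2\omega_i}\quad\text{and}\quad E_iK_{\alpha_i}^{-1}K_{2\omega_i}.
\end{equation}
The span of the entries of all the $M$ is an algebra. Indeed, the matrix $M$ of $Y\otimes Y'$ is $R_{00'}^{-1}M_0R_{00'}M_{0'}$, and the partial transpose of $R_{00'}$ is invertible. Since $\ell$ is odd, it follows that \emph{the entries of the matrices $M$ span every $U_\chi$}.

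Formula \eqref{E:R} also defines $L^\pm$ and $M$ for modules of Lusztig's form at $\hbar=0$, compatibly with subquotients. For the Frobenius pullback of a $G$-module, only the terms with $\ell\mid k$ survive. Then $R_{01}$ is a diagonal matrix with entries $K_{\ell\nu}$, times $\prod\exp(c_\alpha e_\alpha\otimes F_\alpha^\ell)$ with constants $c_\alpha\ne0$, and similarly for $R_{10}$. Thus $\chi\mapsto(\chi_-,\chi_+)=(\chi(L^-),\chi(L^+))$ is the usual isomorphism \cite{DKP,DL} from $\Spec Z_0$ to the group
$$G^*=\{(b_-,b_+)\in B_-\times B_+:\text{the $T$-components are mutually inverse}\}.$$
The matrix $M$ gives $\psi(\chi)=\chi_-\chi_+^{-1}$. The map $\psi:G^*\to\Go$ is the quotient by right multiplication by $\Gamma=\{\varepsilon\in T:\varepsilon^2=1\}$.

Finally, $z_Y=\tr_Y(K_{2\varrho}^{-1}M)$ is central. On a module of highest weight $\nu$ it acts by the character of $Y$ at $\xi^{2(\nu+\varrho)}\in T$. So the $z_Y$ generate a copy of $\mathcal O(T/W)$. We use the following known results.

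\begin{theorem}[\cite{DKP,BGl,BGo}]\label{T:center}
The algebras $U$ and $U\otimes U$ are domains. The center of $U$ is generated by $Z_0$ and the $z_Y$. Its spectrum is the fiber product
$$\{(\chi,\tau)\in G^*\times T/W:\psi(\chi)\text{ and }\tau^\ell\text{ have the same image in }T/W\}.$$
Over the smooth locus, $U$ is an Azumaya algebra of degree $n$. At a point which is unramified over $G^*$, the simple module is projective over $U_\chi$.
\end{theorem}

A point $(\chi,\tau)$ is smooth if $\tau$ is unramified. It is also smooth if $\psi(\chi)$ is regular, since $G\to T/W$ is smooth at regular elements \cite{St}.

\subsection{The algebra isomorphism $\sigma$}
Let $e=(u,x)\in E$. Choose lifts $\gamma,\gamma'\in G^*$ of the labels $u$ and $u\mu(x)$, and put $\chi=\gamma^{-1}\gamma'$. Then $\psi(\chi)=\gamma_+^{-1}\mu(x)\gamma_+$. So $(\chi,\tau(x))$ is a smooth point of the spectrum of the center. Let $\A_e$ be the fiber of $U$ at this point.

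Each $\varepsilon\in\Gamma$ defines a character of $U$, with $K_\nu\mapsto\nu(\varepsilon)$ and $E_i,F_i\mapsto0$. The commuting automorphisms $l_\varepsilon=(\varepsilon\otimes\Id)\Delta$ and $r_\varepsilon=(\Id\otimes\varepsilon)\Delta$ send $L^\pm$ to $\varepsilon L^\pm$ and $L^\pm\varepsilon$. They fix $\kappa$ and the $z_Y$. Changing the lifts replaces $\chi$ by some $\varepsilon\chi\varepsilon'$, and we identify the two fibers by $l_\varepsilon r_{\varepsilon'}$. In this way $\A$ becomes a bundle of matrix algebras on $E$, with a section $\kappa$.

Define matrices with entries in $U_\hbar\otimes U_\hbar$ by
$$N_1=M_1,\qquad N_2=L_1^+M_2(L_1^+)^{-1},\qquad\text{so that }N_1N_2=\Delta M.$$

\begin{proposition}\label{P:sigma}
At a good crossing, with lifts chosen for its four labels, there is a unique algebra isomorphism $\sigma:\A_{e_1}\otimes\A_{e_2}\to\A_{e_4}\otimes\A_{e_3}$ such that
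\begin{equation}\label{E:artin}
\sigma(N_1)=N_2,\qquad\sigma(N_1N_2)=N_1N_2
\end{equation}
for all auxiliary modules. It satisfies $\sigma\circ\Delta=\Delta$ and is independent of the lifts. The pair $(\A,\sigma)$ is a projective braiding.
\end{proposition}
The map $\sigma$ is the birational automorphism of \cite{Re,Ga,KR1}, followed by the flip. Since we need it on all of $S$, we give a proof in Appendix \ref{A:sigma}.

\subsection{Diagonal colors and the normalization of $c$}
The weight modules of the unrolled quantum group form a ribbon category with pivot $\kappa$ \cite{GP2}. Its braiding $c^H$ is the flip composed with \eqref{E:R}, where $q=\xi$ and the sums are restricted to $k<\ell$.

For $\lambda\in\h'$, let $V_\lambda$ be the quotient of the Verma module of highest weight $\frac{\lambda}{4\pi i}+(\ell-1)\varrho$ by the images of the $F_\alpha^\ell$. A PBW basis identifies it with $\C^n$. Its central character is $\chi=(e^{\lambda/2},e^{-\lambda/2})$, $\tau=e^{\lambda/\ell}$. For $t\in\h$, lift the label $e^t$ to $(e^{t/2},e^{-t/2})$. Then $\A_{(e^t,x_\lambda)}=\End V_\lambda$. The module $V_0$ is the Steinberg module $\St$, which is also the Weyl module of highest weight $(\ell-1)\varrho$.

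\begin{lemma}\label{L:unrolled}
On $V_{\lambda_1}\otimes V_{\lambda_2}$, the braiding $c^H$ implements $\sigma$.
\end{lemma}
\begin{proof}
Take Verma modules over $U_\hbar$ with the same highest weights. They are stable under the divided powers of the $E_i$, by the formula for commuting these with the $F_j$. Hence $R$ acts on their tensor product. Conjugation by $R$, followed by the flip, satisfies \eqref{E:artin} by Step 1 of Appendix \ref{A:sigma}. Set $\hbar=0$ and pass to $V_{\lambda_2}$ in the second factor. The terms of \eqref{E:R} with some $k\ge\ell$ vanish, and what remains descends to $V_{\lambda_1}\otimes V_{\lambda_2}$.
\end{proof}

Let $\widetilde\h'$ be the universal cover of $\h'$. Map $\h\times\widetilde\h'$ to $E$ by $(t,\lambda)\mapsto(e^t,x_\lambda)$.

\begin{theorem}\label{T:c}
The projective braiding $(\A,\sigma)$ has a linearization $(\V,c)$ with the following property. The pullback of $\V$ to $\h\times\widetilde\h'$ is isomorphic to the family of modules $V_\lambda$, in such a way that $c$ becomes $c^H$.
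\end{theorem}
\begin{proof}
Lemma \ref{L:unrolled} with $\lambda_1=\lambda_2=0$ shows that Theorem \ref{T:lin} applies. Take the $p$-splitting $\V$ and the horizontal $c$ from its proof.

Lift $x_\lambda$ to $(1,e^\lambda,\lambda)\in\wh X$. Let $\phi$ be a primitive of the closed form $\exp^*(a\varpi+\beta)$ on $\h$. The $2$-form in \eqref{E:P} pulls back to $d\alpha_0$, where
$$\alpha_0=\tfrac a2(t,d\lambda)+\phi(t+\lambda)-\phi(t).$$
Consider the module isomorphisms $\V\cong V_\lambda$ under which the PBW volume element $v$ has $\alpha(v)=\alpha_0$. They exist locally and are unique up to a constant. As $\h\times\widetilde\h'$ is simply connected, one exists globally.

At a crossing $(e^t,x_{\lambda_1},x_{\lambda_2})$, the lift of the color of $e_4$ is the chosen lift of $x_{\lambda_2}$ multiplied on the right by $e^{\lambda_1}\in B$. So by \eqref{E:P} the right side of \eqref{E:hor} is
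$$\tfrac a2(\lambda_1,d\lambda_2)-\tfrac a2(\lambda_2,d\lambda_1)+(a\lambda_2+w,d\lambda_1)=d\big(\tfrac a2(\lambda_1,\lambda_2)+(w,\lambda_1)\big).$$
Moreover $\det c^H=\det\xi^{H\otimes H}$ is the exponential of a polynomial in $\lambda_1,\lambda_2$. Hence $c=e^{Q(\lambda_1,\lambda_2)}c^H$ for a polynomial $Q$. Now divide $c$, on all of $S$, by $e^{Q(\lambda(x),\lambda(y))}$. Both sides of \eqref{E:braid} change by the same factor.
\end{proof}

We fix this linearization from now on. Once lifts of the labels are chosen, each $\V_e$ is a simple object of $\cat$ and $c$ is $U$-linear.

\subsection{Sideways invertibility}
Fix a good crossing and write $V_k=\V_{e_k}$ for $k=1,\dots,4$.

\begin{lemma}\label{L:ptr}
For all $f\in\End_\C(V_1)$ we have $\ptr\big(c(f\otimes\Id)c^{-1}\big)=\tr(\kappa f)\Id_{V_4}$.
\end{lemma}
\begin{proof}
Call the left side $\Xi(f)$. For an auxiliary module $Y$, let $\varphi_Y\in\End(Y)$ be the partial trace of $M$ on $Y\otimes V_3$. By \eqref{E:artin},
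\begin{equation}\label{E:Xi}
(\Id_Y\otimes\Xi)(M)=L^+\varphi_Y(L^+)^{-1}\quad\text{on }Y\otimes V_4.
\end{equation}
The map $\varphi_Y$ is $U$-linear. So it lies in the space $J\subset\End(Y)$ of invariants of the small quantum group for the adjoint action. This space is a submodule for Lusztig's form, and is a Frobenius pullback \cite{Lu}.

For $\varphi\in J$, the identities $(\Delta\otimes\Id)R=R_{13}R_{23}$ and $(S\otimes\Id)R=R^{-1}$, with $S$ the antipode, show that $R_{01}\varphi R_{01}^{-1}$ is the image of $\varphi\otimes1$ under the $R$-matrix of $J\otimes U$. That $R$-matrix and its inverse have entries in $Z_0$. So conjugation by $R_{01}$, and hence by $L^+$, maps $J\otimes Z_0$ onto itself. Thus $\Xi$ sends the entries of $M$ to scalars. These entries span $\End_\C(V_1)$, so $\Xi$ is scalar valued.

As $c$ is $U$-linear, $\Xi$ commutes with the adjoint action of $U$. As $V_1$ is simple, it follows that $\Xi(f)=s\tr(\kappa f)$ for some $s\in\C$. To find $s$, take $Y=\St$. For any $V\in\cat$ of dimension $n$, the partial trace of $M$ on $\St\otimes V$ is a scalar. On the highest weight vector it equals
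\begin{equation}\label{E:St}
\tr_V\big(\kappa K_{2(\ell-1)\varrho}\big)=n.
\end{equation}
So \eqref{E:Xi} reads $sn=n$.
\end{proof}

Let $s_L^+:V_4^*\otimes V_1\to V_3\otimes V_2^*$ be the rotation of $c$ by the left duality. Let $s_R^-$, in the opposite direction, be the rotation of $c^{-1}$ by the right duality. These are the sideways morphisms of \cite[\S4.2]{BGPR}.

\begin{proposition}\label{P:side}
The maps $s_L^+$ and $s_R^-$ are mutually inverse.
\end{proposition}
\begin{proof}
Take bases of eigenvectors of $\kappa$, indexed by $i,j,l,k$ for $V_1,V_2,V_3,V_4$. The entries of $s_L^+$ are $c^{kl}_{ij}$. Those of $s_R^-$ are $(c^{-1})^{ij}_{kl}\kappa_j/\kappa_k$, which equals $(c^{-1})^{ij}_{kl}\kappa_l/\kappa_i$ because $c$ commutes with $\kappa\otimes\kappa$. Lemma \ref{L:ptr}, applied to matrix units, says that
$$\sum_{j,l}c^{kl}_{ij}\,(c^{-1})^{i'j}_{k'l}\,\kappa_l=\kappa_i\,\delta_{ii'}\delta_{kk'}.$$
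This is $s_R^-s_L^+=\Id$, and both spaces have dimension $n^2$.
\end{proof}

\subsection{The modified dimension}
The projective objects of $\cat$ carry a nonzero two-sided modified trace $\mt$ \cite{GP2}. The module $\St$ generates this ideal, so we may normalize by $\mt_\St(\Id)=1$. If $x$ is unramified, then $V=\V_{(u,x)}$ is projective by Theorem \ref{T:center}. Computing $\mt_{\St\otimes V}(M)$ by its two partial traces and using \eqref{E:St} gives $\mt_V(z_\St)=n$. By the Weyl character formula,
\begin{equation}\label{E:d}
\mt_V(\Id)=\qd(x):=n\prod_{\alpha\in\Phi^+}\frac{\sinh\big((\alpha,\lambda)/2\ell\big)}{\sinh\big((\alpha,\lambda)/2\big)}.
\end{equation}
The right side extends holomorphically, without zeros, to $\h'$. It depends only on $\lambda$, so it is gauge invariant.

\section{Invariants of tangles and links}\label{S:inv}
It remains to evaluate diagrams and to remove the dependence on the shadow. Apart from the use of shadows, the scheme is that of \cite[\S4]{BGPR}.

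\subsection{The functor $F$}
Let $D$ be a colored diagram with a good shadow, whose leftmost label is $u$. Assign $\V_e$ to an upward edge, $\V_e^*$ to a downward edge, $c^{\pm1}$ to the crossings, and the duality morphisms to cups and caps. Once the labels are lifted, this is a planar graph with coupons in the pivotal category $\cat$. Let $F(D,u)$ be its value. As a linear map it is built from $c$ and $\kappa$ alone. So it is independent of the lifts and holomorphic in $u$ and the colors. It is also compatible with composing and juxtaposing shadowed diagrams.

\begin{lemma}\label{L:reg}
If $D$ and $D'$ are related by colored Reidemeister II and III moves, and $u$ is good for both, then $F(D,u)=F(D',u)$.
\end{lemma}
\begin{proof}
These moves are generated by the parallel and antiparallel II moves and the positive III move. Between good diagrams, these hold by definition, by Proposition \ref{P:side} and by \eqref{E:braid}. For a fixed sequence of moves, all intermediate diagrams are good when $u$ lies in a dense open set. The general case follows by continuity in $u$.
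\end{proof}

\subsection{Gauge invariance and the twist}
Let $D$ be a diagram of a $1$-$1$ tangle, oriented upward, with the same color $x$ at both ends. Then $F(D,u)$ is an endomorphism of a simple module, so it is a scalar $\brk{D,u}$.

\begin{lemma}\label{L:gauge}
The scalar $\brk D=\brk{D,u}$ is independent of $u$, and $\brk{g\cdot D}=\brk D$ for all $g\in G$.
\end{lemma}
\begin{proof}
Add a strand of color $y$ on the right of $D$ and put a positive crossing on top. Slide $D$ through this crossing. It passes over the new strand, so its colors are unchanged, and its left label becomes $u\mu(x\rhd y)$. Lemma \ref{L:reg} gives $\brk{D,u}=\brk{D,ug}$ for all regular $g$ such that both sides are defined. By continuity, $\brk{D,u}$ is constant.

Now add the strand on the left instead, so that $D$ passes under it. We get $\brk{D,u\mu(y)}=\brk{\mu(y)\cdot D,u}$ for generic $u$. This proves the second claim, since $\mu(X)$ generates $G$.
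\end{proof}

\begin{theorem}\label{T:tangle}
If $D$ and $D'$ represent isotopic framed decorated tangles, and $u$ is good for both, then $F(D,u)=F(D',u)$.
\end{theorem}
\begin{proof}
By the colored Reidemeister theorem \cite[\S2.3]{BGPR} and Lemma \ref{L:reg}, it remains to compare the left and right positive curls. By Lemma \ref{L:gauge}, their values are $G$-invariant holomorphic functions on $X$. They agree on diagonal colors, by Theorem \ref{T:c} and because the unrolled category is ribbon. The orbits of these colors are dense.
\end{proof}

\subsection{The link invariant}
Let $D$ be a diagram of a link $L$ with an admissible decoration. View $D$ on the sphere and cut it at an edge with unramified color $x$. This gives a $1$-$1$ diagram $D_x$. Define
$$Z(L)=\qd(x)\brk{D_x}\in\C.$$

\begin{theorem}\label{T:main}
Let $G$ be a simply connected complex simple Lie group. Let $\ell\ge3$ be odd, and prime to $3$ in type $G_2$.
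\begin{enumerate}
\item The number $Z(L)$ depends only on the framed isotopy class and the gauge class of the admissibly decorated link $L$. It is a holomorphic function of the colors of a fixed diagram.
\item Suppose that all colors are unramified and have Borel subgroup $B$. Then $Z(L)$ is the renormalized invariant of the unrolled quantum group \cite{GP1,GP2}, with components colored by the corresponding $V_\lambda$ and with $\mt_\St(\Id)=1$.
\item There is a nowhere vanishing function $I(L)$, with the properties in (1), such that $Z(L)^{n^2}/I(L)$ depends only on the framed link, on $\rho$ and on the classes in $T/W$ of the $\tau(x)$. This ratio is independent of the linearization. For $G=\SL_2(\C)$ and the colors allowed in \cite{BGPR}, it is the $n^2$-th power of the invariant defined there.
\end{enumerate}
If $\ell$ is also prime to the determinant of the Cartan matrix and to the coefficients of the highest root, then every flat $G$-connection on the complement of a nonempty link has an admissible decoration.
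\end{theorem}
\begin{proof}
(1) Choose a good shadow of $D$ and lift its labels. By \eqref{E:d}, $Z(L)$ is the modified trace of a cutting presentation of a spherical graph in $\cat$. By \cite[Theorem 5]{GPV} this does not depend on the projective edge which is cut, or on the presentation. By Lemma \ref{L:gauge} it is independent of the shadow and gauge invariant. Given a framed Reidemeister move, cut outside the disk where it takes place and apply Theorem \ref{T:tangle}. Being good and being unramified are open conditions, so $Z$ is holomorphic.

(2) For diagonal colors, take labels in $T$ and lift $\lambda$ to $\widetilde\h'$ once for each component. By Theorem \ref{T:c}, $F$ is then the functor of the unrolled category. The modified dimensions agree, since the derivation of \eqref{E:d} applies in that category too. In general, act by a regular dominant cocharacter of $T$ and let its argument tend to $0$. The colors $[1,b,\lambda]$ converge to the $x_\lambda$, and we conclude by (1).

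(3) Let $I$ be the product of $(\det c)^{\pm1}$ over the crossings. The lines $(\det\V_e)^{\otimes n}$ cancel in pairs, so $I\in\C^*$. Taking determinants in \eqref{E:braid} shows that $\det c$ satisfies the braid relation up to an $n$-th root of unity. This root is constant on $K$, and it is $1$ at $(1,x_0,x_0,x_0)$. The Reidemeister II moves are clear. On a diagonal color both curls have value $\det c^H$. So the proofs of Lemmas \ref{L:reg} and \ref{L:gauge} and of Theorem \ref{T:tangle} apply to $I$.

The ratio $Z^{n^2}/I$ is unchanged if $c$ is rescaled at any one crossing. Hence it can be computed from any simple modules of the $\A_e$, equipped with bases, and any maps of determinant $1$ implementing $\sigma$. For a given shadow, these data involve only $\rho$ and the classes of the $\tau(x)$.

For $\SL_2(\C)$, restrict the modules to the subalgebra generated by $E$, $F$ and $K_\alpha^{\pm1}$. The recipe just given is then that of \cite[\S6]{BGPR}: the algebra isomorphism comes from the same $R$-matrix, and the pivot and modified trace are the same. The holonomies $\varphi_\pm(\chi)$ used there agree with $\chi_\pm$ up to a fixed conjugation and a common scalar factor, so the flat connections agree too.

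The last assertion is Lemma \ref{L:exist}.
\end{proof}

\begin{remark}
The linearization is chosen once for each pair $(G,\ell)$, and we do not claim that it is unique. By (3), another choice changes $Z^{n^2}$ only by a nowhere vanishing holomorphic invariant. The limit argument in (2) is the one used in \cite{BGPR} for semi-cyclic modules of quantum $\mathfrak{sl}(2)$.
\end{remark}

\begin{example}
Let $L$ be a framed oriented hyperbolic link. Lift its holonomy to $\SL_2(\C)$ so that all meridians are unipotent, and compose with the principal homomorphism $\SL_2(\C)\to G$. Each meridian becomes regular unipotent, so it lies in a unique Borel subgroup. Taking $\lambda=0$ gives a preferred admissible decoration. So the complete hyperbolic structure determines a complex number $Z(L)$ for every $G$ and $\ell$.
\end{example}

\appendix
\section{Proof of Proposition \ref{P:res}}\label{A:res}
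Coefficients are $\C^*$ unless indicated. For a smooth closed hypersurface $H$ in a complex manifold $O$, the residue map fits in the exact sequence
\begin{equation}\label{E:gysin}
H^2(O)\to H^2(O\setminus H)\to H^1(H)\to H^3(O).
\end{equation}
This sequence is natural for maps transverse to $H$. We also use two standard facts. On a connected complex manifold, $H^1$ restricts injectively to the complement of a proper analytic subset. Removing an analytic subset of codimension at least $2$ does not change $H^2$.

Put $C=\bigsqcup C_i$ and $G'=\Go\cup C$. Then $G\setminus G'$ has codimension at least $2$. Define
$$E^0=\{(u,x):u\in C,\ u\mu(x)\in\Go\},\quad E^1=\{(u,x):u\in\Go,\ u\mu(x)\in C\}.$$
By Lemma \ref{L:div}, the complement of $E\cup E^0\cup E^1$ in $G\times X$ has codimension at least $2$. Let $o\in H^2(E)$ satisfy $\delta o=0$, and let $s^0,s^1$ be its residues along $E^0,E^1$.

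\medskip\noindent\textbf{Step 1}: \emph{There is a unique $s(o)\in H^1(C)$ such that $s^0$ is its pullback by $u$, and $-s^1$ is its pullback by $u\mu(x)$.}

Using $v=u\mu(x)$ as a coordinate, view $E^1$ as the complement of a hypersurface in $C\times X$. Take the residue of $\delta o=0$ along the locus where the right label $v$ is in $C$ and the other three labels are in $\Go$. Only $e_2$ and $e_3$ contribute, so
$$s^1(v,y)=s^1(v,x).$$
Here $v,x,y$ are independent coordinates. By injectivity of restriction, the equality holds wherever both sides are defined.

Fixing $y$, we see that $s^1$ extends over $\{v\in C:v\mu(y)^{-1}\in\Go\}\times X$. These open sets cover $C\times X$. So $s^1$ has no monodromy around the removed hypersurface, and it extends to $C\times X$. As $X$ is simply connected, it is pulled back from $C$.

Next take the residue along the locus where the bottom label $v$ is in $C$. Only $e_1$ and $e_2$ contribute, and we get $s^1(v)+s^0(v,y)=0$. This proves Step 1.

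\medskip\noindent\textbf{Step 2}: \emph{The image of $s(o)$ in $H^3(G')$ comes from $H^3(G)$.}

The obstruction lies in the fourth cohomology of $G$ with supports in $G\setminus G'$. The local cohomology sheaves vanish in degrees below $4$, so it suffices to show that the obstruction vanishes locally.

The open sets $O_x=\Go\mu(x)^{-1}$ cover $G$. The restriction of $o$ to $(\Go\cap O_x)\times\{x\}$ has residue $s(o)$ along $C\cap O_x$. By \eqref{E:gysin}, the image of $s(o)$ vanishes in $H^3(G'\cap O_x)$. So the obstruction vanishes on $O_x$.

\medskip\noindent\textbf{Step 3}: \emph{There is a parameter $p=(a,0,\beta)$ with $s(\exp[\PP_p])=s(o)$.}

The pair $(\eta,\varpi)$ defines a class $s_\eta\in H^3(G',\Go;\C)\cong H^1(C;\C)$, whose image in $H^3(G';\C)$ is $[\eta]$. On $(\Go\cap O_x)\times\{x\}$, the class $[\PP_p]$ is, up to sign, the de Rham class of
$$(a\varpi+\beta)(u)-(a\varpi+\beta)(u\mu(x)).$$
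The form $(a\varpi+\beta)(u\mu(x))$ is a primitive of $a\eta$ on all of $O_x$. So the residue along $C\cap O_x$ is, up to sign, the relative class of $(a\eta,a\varpi+\beta)$. Therefore
$$s(\exp[\PP_p])=\exp\big(\pm a\,s_\eta\pm\operatorname{Res}[\beta]\big).$$

Since $H_3(G;\Z)=\Z$, every class in $H^3(G)$ has the form $\exp(a[\eta])$. By Step 2 we can choose $a$ such that $s(o)-\exp(\pm a\,s_\eta)$ maps to zero in $H^3(G')$. By \eqref{E:gysin}, this difference is the residue of a class in $H^2(\Go)$. Every such class has the form $\exp[\beta]$, because $\Go$ is affine and has the torsion free homology of $T$.

\medskip\noindent\textbf{Step 4}: \emph{Conclusion.}

By Steps 1 and 3, both residues of $o-\exp[\PP_p]$ vanish. So this class extends to $G\times X$. As $G$ is $2$-connected, Lemma \ref{L:X} gives
$$H^2(G\times X)=H^2(G/B)=\exp H^2(G/B;\C).$$
For $w\in P$, the sections of $\PP_{(0,w,0)}$ are the flat connections on the line bundle attached to $\pm w$. Its class is therefore $\pm2\pi i$ times the Chern class of that bundle. These Chern classes span $H^2(G/B;\C)$. Hence $o=\exp[\PP_{(a,w,\beta)}]$ for some $w\in\h$. \qed

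\section{Proof of Proposition \ref{P:sigma}}\label{A:sigma}
Let $\LL\subset U_\hbar\otimes U_\hbar$ be the subalgebra generated by the entries of $N_1^{\pm1}$ and $N_2^{\pm1}$ for all auxiliary modules. Let $\bar\LL$ be its image in $U\otimes U$.

\medskip\noindent\textbf{Step 1}: \emph{The automorphism of $\LL$.}

The algebra $U_\hbar\otimes U_\hbar$ acts faithfully on the sum of all tensor products of two auxiliary modules. Let $\sigma$ be conjugation by $R$, followed by the flip. It fixes $\Delta(U_\hbar)$, hence $L_1^+L_2^+$ and $N_1N_2$. The Yang--Baxter equation $R_{10}R_{12}R_{02}=R_{02}R_{12}R_{10}$ gives $\sigma(L_1^-L_2^+)=L_1^+L_2^-$. Since $N_1=(L_1^-L_2^+)(L_1^+L_2^+)^{-1}$, we get $\sigma(N_1)=N_2$. So $\sigma$ is an automorphism of $\LL$ satisfying \eqref{E:artin}. It exchanges $z_Y\otimes1$ and $1\otimes z_Y$, which therefore both lie in $\LL$.

\medskip\noindent\textbf{Step 2}: \emph{Localization.}

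Let $\Gamma^2$ act on $U_\hbar\otimes U_\hbar$ through the maps $r_\varepsilon\otimes l_\varepsilon$ and $\Id\otimes r_\varepsilon$. It fixes $\LL$. Let $\mathcal K\subset\LL$ be the monoid generated by the $K_{2\omega_i}\otimes1$ and $K_{2\omega_i}\otimes K_{2\omega_i}$. We claim that for every $\Gamma^2$-invariant $z$ there is a $k\in\mathcal K$ with $zk\in\LL$.

For $f=F_i$ or $f=E_iK_{\alpha_i}^{-1}$, the elements
$$f\otimes1\quad\text{and}\quad K_{\alpha_i}^{-1}\otimes f=\Delta f-f\otimes1$$
are invariant. Monomials in them, multiplied by the $K_\nu\otimes K_{\nu'}$, span $U_\hbar\otimes U_\hbar$. Each such product is an eigenvector of $\Gamma^2$, and it is invariant exactly when $\nu,\nu'\in2P$. The claim is clear for $K_{2\nu}\otimes K_{2\nu'}$. It holds for the displayed elements by \eqref{E:entries}, since $\LL$ contains the entries of $M_1$ and $\Delta M$. It passes to monomials because $\mathcal K$ commutes with each factor up to a power of $q$, and then to sums.

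\medskip\noindent\textbf{Step 3}: \emph{Specialization.}

Applying the counit to the first factor of $\sigma^{\pm1}(K_{2\omega_i}\otimes1)$ gives $K_{2\omega_i}$. As $U\otimes U$ is a domain, $\sigma^{\pm1}(k)$ is nonzero modulo $\hbar$ for all $k\in\mathcal K$.

Suppose $z\in\LL$ equals $\hbar z'$ with $z'\in U_\hbar\otimes U_\hbar$. Then $z'$ is invariant, so $z'k\in\LL$ for some $k\in\mathcal K$. Thus $\sigma^{\pm1}(z)\sigma^{\pm1}(k)=\hbar\,\sigma^{\pm1}(z'k)$, which forces $\sigma^{\pm1}(z)\equiv0$ modulo $\hbar$. Hence $\sigma$ induces an automorphism of $\bar\LL$.

\medskip\noindent\textbf{Step 4}: \emph{Fibers.}

The Frobenius pullback of a simple $G$-module is a quotient of a Weyl module. So $\bar\LL$ contains a central copy of $\mathcal O(G\times G)$, embedded by
$$(\chi_1,\chi_2)\mapsto(g,g')=\big(\psi(\chi_1),\ \chi_{1+}\psi(\chi_2)\chi_{1+}^{-1}\big).$$
The element $\mm=\prod_i\mm_i(g)\mm_i(gg')$ is the $\ell$-th power of the product of the generators of $\mathcal K$. By Step 2, $\bar\LL[\mm^{-1}]=(U\otimes U)^{\Gamma^2}$. The group $\Gamma^2$ acts freely on $G^*\times G^*$ with quotient $\{\mm\ne0\}$. By Galois descent, the fiber of $\bar\LL$ at $(g,g')$ is $U_{\chi_1}\otimes U_{\chi_2}$.

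By \eqref{E:artin}, $\sigma$ maps this fiber isomorphically to the fiber at $(gg'g^{-1},g)$. Consider a good crossing $(u,x,y)$, and let $\gamma$ lift $u$. Its bottom edges give the point $\gamma_+^{-1}(\mu(x),\mu(y))\gamma_+$. Its top edges give $\gamma_+^{-1}(\mu(x\rhd y),\mu(x))\gamma_+$. So $\sigma$ maps the first fiber to the second. It exchanges the two copies of each $z_Y$, and so it induces the required isomorphism.

The entries of $N_1$ and $N_2$ generate the source. This gives uniqueness and holomorphic dependence. The maps $\sigma\circ\Delta$ and $\Delta$ both factor through $U_{\chi_1\chi_2}$ and agree on the entries of $M$, so they are equal. Changing the lift of the bottom, top or right label fixes $N_1$ and $N_2$. Changing $\gamma$ conjugates both by the same $\varepsilon$, in the source and in the target. By uniqueness, $\sigma$ is independent of the lifts.

\medskip\noindent\textbf{Step 5}: \emph{The braid relation.}

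On three strands put $N_3=L_1^+L_2^+M_3(L_1^+L_2^+)^{-1}$. The entries of $N_1$ generate the first tensor factor. Adding those of $N_2$ gives the second, and adding those of $N_3$ gives the third. By \eqref{E:artin} and $\sigma\circ\Delta=\Delta$, the maps $\sigma\otimes\Id$ and $\Id\otimes\sigma$ send $(N_1,N_2,N_3)$ to
$$(N_2,\,N_2^{-1}N_1N_2,\,N_3)\quad\text{and}\quad(N_1,\,N_3,\,N_3^{-1}N_2N_3).$$
These are Artin's automorphisms of the free group, which satisfy the braid relation. \qed

\end{document}
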